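\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\square$}

\title{Dupin submanifolds are taut}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C40, 53C42, 14P20}
\keywords{Dupin submanifolds; taut submanifolds; Nash manifolds; focal sets}

\begin{document}

\begin{abstract}
We prove that every properly embedded Dupin submanifold of Euclidean
space is taut, with no assumption on the multiplicities of the principal
curvatures. We also show that, in each dimension, only finitely many
compact manifolds admit a taut embedding.
\end{abstract}

\maketitle

\section{Introduction}

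A properly embedded submanifold $M$ of $\R^N$ is said to be \emph{taut} if
each function $L_x(p)=\frac12|p-x|^2$ that is a Morse function on $M$ is
perfect for $\Z_2$-homology. This notion originates in the work of
Banchoff~\cite{Ba} and of Carter and West~\cite{CW}. The basic examples are
the orbits of isotropy representations of symmetric spaces
(\emph{s-representations}) and the isoparametric submanifolds.

Tautness has a local counterpart. A \emph{curvature surface} of $M$ is a
connected submanifold $S\subset M$, together with a unit normal field $\xi$ of
$M$ that is parallel along $S$, such that each $T_pS$ is a full eigenspace of
the shape operator $A_\xi$. One calls $M$ \emph{Dupin} if the corresponding
eigenvalue is constant along every curvature surface. It is \emph{proper Dupin}
if, in addition, the multiplicities of the principal curvatures are constant on
the unit normal bundle. Miyaoka~\cite{Mi} and Pinkall~\cite{Pi2} proved that
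taut submanifolds are Dupin. Thorbergsson~\cite{Th} proved that complete
embedded proper Dupin hypersurfaces are taut, and Pinkall~\cite{Pi2} extended
this to higher codimension. However, many taut submanifolds are not proper
Dupin. The question whether the Dupin condition alone implies tautness goes back
to the book of Cecil and Ryan~\cite{CR1} (see also~\cite{CR2,Ce}) and, as far as
we know, has remained open. We answer it in the affirmative.

Throughout, submanifolds are connected, embedded and of class $C^\infty$, and
they have positive dimension and codimension.

\begin{thm}\label{main}
Let $M$ be an $n$-dimensional Dupin submanifold of $\R^N$. Then:
\begin{enumerate}
\item[1.] $M$ is real analytic and lies in a real algebraic set of
dimension~$n$. If $M$ is a hypersurface, it lies in the zero set of a nonzero
polynomial whose degree is bounded in terms of $N$ only.
\item[2.] If $M$ is properly embedded, then it is taut.
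\item[3.] If $M$ is compact, then its focal set is semialgebraic of codimension
at least two, and $M$ is diffeomorphic to a member of a finite list of manifolds
that depends only on~$n$.
\end{enumerate}
Conversely, a submanifold is Dupin if it is taut, or if its focal set contains
no hypersurface.
\end{thm}

A submanifold of a round sphere is Dupin, or taut, in the sphere if and only if
it is so in the surrounding Euclidean space. Thus the theorem covers compact
Dupin hypersurfaces of spheres. Part~1 was known for proper Dupin hypersurfaces,
by Cecil, Chi and Jensen~\cite{CCJ}, and for compact taut submanifolds, by
Chi~\cite{Ch}. Compact manifolds admitting a taut embedding have been classified
in dimensions up to three~\cite{Ba,PT}, and part~3 shows that their number is
finite in every dimension.

Our proof loosely resembles the description by Gorodski and Olmos~\cite{GO} of
inhomogeneous almost symmetric submanifolds. They rebuild such a submanifold
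from a regular point, as a union of symmetric submanifolds, and then find that
the regular part leaves no freedom at the singular points. We work with
the round spheres that sweep out the regular part of a Dupin hypersurface. No
group is available here, and algebraic operators on jets take its place. The use
of successive curvature circles to prove algebraicity is due to Pinkall and was
carried out in~\cite{CCJ}. What we add is that the degree so obtained is
universally bounded, and that this bound forces all regular pieces to lie on a
single analytic hypersurface. A lemma on degenerate critical points then shows
that every $L_x$ is a Morse--Bott function, and a theorem of
Wiesendorf~\cite{Wi} gives tautness. The results of~\cite{GO} are
used only in section~\ref{constr}, where we determine which of their
submanifolds are taut.

\section{Preliminary material}

Let $M$ be a submanifold of $\R^N$ with second fundamental form $\alpha$, and
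define $e:\nu M\to\R^N$ by $e(v)=p+v$ for $v\in\nu_pM$. The \emph{focal set} is
the set of critical values of $e$. The critical points of $L_x$ are the foot
points $p$ of the vectors $v\in e^{-1}(x)$. The Hessian of $L_x$ at such a point
is $I-A_v$, and $\ker de_v$ is the horizontal lift of $\ker(I-A_v)$.

We call $v\in\nu_pM$ a \emph{fold} if $1$ is a simple eigenvalue of $A_v$ and
its eigenvector $X$ satisfies
\[ \langle(\nabla_X\alpha)(X,X),v\rangle\neq0. \]
At a critical point, the third derivative of a function along a curve depends
only on the initial velocity, provided this lies in the kernel of the Hessian.
For $L_{e(v)}$ and a geodesic with velocity $X$, this derivative is
$-\langle(\nabla_X\alpha)(X,X),v\rangle$. So $v$ is a fold if and only if the
Hessian of $L_{e(v)}$ at $p$ has a one-dimensional kernel on which the third
derivative is nonzero.

\begin{lem}\label{folds}
\begin{enumerate}
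\item[(a)] $M$ is Dupin if and only if it has no folds.
\item[(b)] Let $v\in\nu_pM$ be a fold. Then the folds near $v$ form a
hypersurface $\Sigma$ of $\nu M$ whose foot points fill a neighborhood of $p$.
The map $e|_\Sigma$ is an immersion, and $v'$ is tangent to $e(\Sigma)$ at
$e(v')$ for each $v'\in\Sigma$.
\end{enumerate}
\end{lem}

\Pf Let $(S,\xi)$ be a curvature surface with eigenvalue $\lambda$. For vector
fields $X$, $Y$, $Z$ on $S$, differentiation of
$\langle\alpha(Y,Z),\xi\rangle=\lambda\langle Y,Z\rangle$ gives
\begin{equation}\label{cod}
\langle(\nabla_X\alpha)(Y,Z),\xi\rangle=X(\lambda)\langle Y,Z\rangle.
\end{equation}
The left-hand side is symmetric by the Codazzi equation, so $\lambda$ is
constant if $\dim S\geq2$. If $\dim S=1$ and $\lambda$ is not constant, then
$\lambda$ and its derivative are both nonzero at some point, and there
$\xi/\lambda$ is a fold.

Conversely, let $v$ be a fold. For $v'$ near $v$, the operator $A_{v'}$ has a
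simple eigenvalue $\mu(v')$ near $1$, with unit eigenvector $X(v')$. The
integral curve through $v$ of the horizontal lift $X^h$ defines a
one-dimensional curvature surface, and $X^h(\mu)\neq0$ by~(\ref{cod}). This
proves~(a).

Since $\mu$ is homogeneous of degree one, $\Sigma=\{\mu=1\}$ is a hypersurface
transversal to the rays of $\nu M$. It consists of folds, by continuity, and it
is transversal to $\ker de=\R X^h$. Hence $e|_\Sigma$ is an immersion, and its
tangent space is the image of $de$, which contains the normal space of $M$.
This proves~(b). \EPf

\begin{lem}\label{tube}
Let $M$ be Dupin of codimension at least two, and let $U\subset M$ be open,
connected and relatively compact. For small $\epsilon>0$, the tube
$T=\{p+\epsilon\xi: p\in U,\ \xi\in\nu_pM,\ |\xi|=1\}$ is a connected Dupin
hypersurface.
\end{lem}

\Pf The principal curvatures of $T$ at $p+\epsilon\xi$ are the constant
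$-1/\epsilon$, on the vertical space, and the numbers
$\lambda/(1-\epsilon\lambda)$, on the horizontal lifts of the
$\lambda$-eigenspaces of $A_\xi$. A one-dimensional curvature surface of the
second kind comes from a curvature surface of $M$, so its principal curvature is
constant. Curvature surfaces of higher dimension impose no condition,
by~(\ref{cod}). \EPf

\medskip

The next lemma produces folds. Its proof uses the familiar device of maximizing
a homogeneous form on the unit sphere.

\begin{lem}\label{degenerate}
Let $h_s$ be a smooth one-parameter family of functions near $0\in\R^n$. Assume
that $h=h_0$ is real analytic and has a critical point at $0$, and that
$\partial_s|_{s=0}\,d^2h_s(0)$ is definite on $E=\ker d^2h(0)$. Then one of the
following holds:
\begin{enumerate}
\item[(a)] Near $0$, the critical set of $h$ is a submanifold of dimension
$\dim E$.
\item[(b)] There are pairs $(y,s)$ arbitrarily close to $(0,0)$ such that
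$d^2h_s(y)$ has a one-dimensional kernel $\R X$ and $d^3h_s(y)(X,X,X)\neq0$.
\end{enumerate}
\end{lem}

\Pf We may assume that $E\neq0$ and $h(0)=0$. Write $y=(z,w)\in E\oplus E'$, so
that $d^2h(0)=\mathrm{diag}(0,Q)$ with $Q$ invertible. After a linear change of
$z$, and a change of sign of $s$ if needed, the definite form on $E$ is
$-|z|^2$. The equation $\partial_wh=0$ defines an analytic map $w=w(z)$ with
$w(0)=0$ and $dw(0)=0$. Put $g(z)=h(z,w(z))$. The critical points of $h$ near
$0$ are the points $(z,w(z))$ with $dg(z)=0$, so (a) holds if $g$ vanishes
identically. Otherwise
\[ g=g_m+O(|z|^{m+1}), \]
where $g_m\neq0$ is a homogeneous polynomial of degree $m$.

At a point $y=(z,w(z))$, write $\hat Z=(Z,dw(z)Z)$ for $Z\in E$. We have
$dh(E')=0$ there, and differentiation gives $d^2h(\hat Z,E')=0$. The chain rule
therefore yields
\begin{equation}\label{chain}
d^2g(Z,Z)=d^2h(\hat Z,\hat Z),\qquad
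d^3g(Z,Z,Z)=d^3h(\hat Z,\hat Z,\hat Z).
\end{equation}
In particular $m\geq3$.

Let $a$ be a maximum point of $|g_m|$ on the unit sphere of $E$. Replacing $h_s$
by $-h_{-s}$ if necessary, we assume $c:=g_m(a)>0$. Then $\nabla g_m(a)=mc\,a$.
By Euler's identity, $a$ is an eigenvector of $d^2g_m(a)$ with eigenvalue
$\sigma_0=m(m-1)c$. For a unit vector $Z\perp a$, maximality gives
$d^2g_m(a)(Z,Z)\leq mc<\sigma_0$. Hence $\sigma_0$ is the largest eigenvalue of
$d^2g_m(a)$, and it is simple.

Now take $z=ra$, $y=(z,w(z))$ and $s=r^{m-2}\sigma$, where $r>0$ is small and
$|\sigma-\sigma_0|\leq1$. With respect to $\R^n=\hat E\oplus E'$, the matrix of
$d^2h_s(y)$ is
\[ \begin{pmatrix}
r^{m-2}\bigl(d^2g_m(a)-\sigma I\bigr)+O(r^{m-1}) & O(r^{m-2})\\
O(r^{m-2}) & Q+O(r)
\end{pmatrix}. \]
Since $2m-4\geq m-1$, the Schur complement of the lower right block is
\[ r^{m-2}\bigl(d^2g_m(a)-\sigma I+O(r)\bigr). \]
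The largest eigenvalue of the matrix in parentheses is simple, depends
continuously on $\sigma$, and equals $\sigma_0-\sigma+O(r)$. So it vanishes for
some $\sigma$. For this value, the kernel of $d^2h_s(y)$ is spanned by a vector
$X=\hat Z+O(r^{m-2})$, where $Z\to a$ as $r\to0$. By~(\ref{chain}),
\begin{align*}
d^3h_s(y)(X,X,X)&=d^3g(ra)(Z,Z,Z)+O(r^{m-2})\\
&=r^{m-3}\bigl(m(m-1)(m-2)c+o(1)\bigr),
\end{align*}
which is nonzero for small $r$. Thus (b) holds. \EPf

\medskip

Terng and Thorbergsson~\cite{TT} call a properly embedded submanifold $M$ of a
complete Riemannian manifold taut if the energy functional on the paths from $M$
to any non-focal point is perfect. In $\R^N$ this agrees with the definition
above. We shall use the following criterion, whose ``only if'' part is due to
Ozawa~\cite{Oz} in the classical setting.

\begin{thm}[Wiesendorf~\cite{Wi}]\label{wies}
A properly embedded submanifold $M$ of a complete Riemannian manifold is taut
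over $\Z_2$ if and only if, for every $v\in\nu M$, the fiber of the normal
exponential map $\exp^\perp$ through $v$ is, near $v$, a submanifold of
dimension $\dim\ker(d\exp^\perp)_v$.
\end{thm}

Our reference for semialgebraic sets is~\cite{BCR}. A \emph{Nash} function or
submanifold is one that is both real analytic and semialgebraic. Derivatives and
compositions of Nash functions are Nash functions.

\section{Algebraicity of Dupin submanifolds}

We begin with a Dupin hypersurface $M$ of $\R^{n+1}$. Call a point
\emph{regular} if the multiplicities of the principal curvatures are constant
near it. Regular points form an open dense subset. It is classical that, near a
regular point, each principal distribution is smooth and integrable, and that
its leaves are open subsets of round spheres or affine subspaces; see~\cite{Pi1}
or~\cite[Chapter~2]{CR2}.

\begin{prop}\label{degree}
There is an integer $D=D(n)$ with the following property. Every regular point of
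a Dupin hypersurface $M$ of $\R^{n+1}$ has a neighborhood in $M$ on which some
nonzero polynomial of degree at most $D$ vanishes.
\end{prop}

\Pf There are finitely many possible lists of multiplicities, so we fix one,
say $(m_1,\ldots,m_g)$.

Let $\varphi$ be any immersion of an open subset of $\R^n$ into $\R^{n+1}$, with
the unit normal given by the orientation. Arrange its principal curvatures in
decreasing order, and divide them into consecutive groups of sizes
$m_1,\ldots,m_g$. Call a $2$-jet of $\varphi$ \emph{admissible} if no two groups
share a value. Admissible jets form an open semialgebraic set. Let $\Pi_a$ be
the orthogonal projection of $\R^{n+1}$ onto the sum of the principal spaces of
the $a$-th group. It is a Nash function of the admissible jet: it is analytic
because the group is separated from the rest of the spectrum, and semialgebraic
by the Tarski--Seidenberg theorem.

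For $u\in\R^{n+1}$ with $\Pi_au\neq0$ and for $t\in\R$, put
\[ X=\frac{\Pi_au}{|\Pi_au|},\qquad \kappa=(I-\Pi_a)\bar\nabla_XX,\qquad
\Psi_{a,u,t}\,\varphi=\varphi+
\frac{tX+\frac12t^2\kappa}{1+\frac14t^2|\kappa|^2}, \]
where $\bar\nabla$ is the Euclidean derivative. The value of
$\Psi_{a,u,t}\,\varphi$ at a point is a Nash function of $u$, $t$ and the
$3$-jet of $\varphi$ there. Hence its $k$-jet is a Nash function of $u$, $t$ and
the $(k+3)$-jet of $\varphi$. Let $a_1,\ldots,a_n$ be the list in which each
index $a$ is repeated $m_a$ times. It follows that
\begin{equation}\label{sweep}
\bigl(\Psi_{a_n,u_n,t_n}\cdots\Psi_{a_1,u_1,t_1}\,\varphi\bigr)(0)
=\mathcal F(\tau;t_1,\ldots,t_n),\qquad
\tau=(j_0^{3n}\varphi,u_1,\ldots,u_n),
\end{equation}
where $\mathcal F$ is a Nash map on the open semialgebraic set on which all the
steps are defined. The map $\mathcal F$ depends only on $(m_1,\ldots,m_g)$.

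The set $S$ of all pairs $(\tau,\mathcal F(\tau;t))$ is semialgebraic, so it is
described by sign conditions on finitely many polynomials $P_i(\tau,x)$. Each
slice $S_\tau\subset\R^{n+1}$ has dimension at most $n$, and so has empty
interior. Let $P_\tau$ be the product of those $P_i(\tau,\cdot)$ that are not
identically zero. Near a point where $P_\tau\neq0$, all the signs are constant,
so such a point cannot belong to $S_\tau$. Thus $P_\tau$ vanishes on $S_\tau$,
and its degree is at most $D=\sum_i\deg P_i$.

Now let $\varphi$ parametrize $M$ near a regular point $p=\varphi(0)$ with the
given multiplicities. Choose an orthonormal basis $u_1,\ldots,u_n$ of $T_pM$
with $u_j$ in the $a_j$-th principal space. For $a=a_j$ and $u=u_j$, the fields
$X$ and $\kappa$ are defined on $M$ near $p$ and do not depend on the oriented
parametrization. The field $X$ is tangent to the leaves of the $a$-th principal
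distribution, and $\kappa$ is the second fundamental form of the leaf in
$\R^{n+1}$, evaluated at $(X,X)$. The curve
\[ \psi_{j,t}(q)=q+\frac{tX+\frac12t^2\kappa}{1+\frac14t^2|\kappa|^2} \]
is the circle or line through $q$ with unit tangent $X(q)$ and curvature vector
$\kappa(q)$. Since the leaf through $q$ is spherical or affine, this curve is a
reparametrized geodesic of the leaf. Consequently, for small $t$, the map
$\psi_{j,t}$ is an orientation preserving local diffeomorphism of $M$ near $p$,
and $\Psi_{a_j,u_j,t}$ acts on parametrizations of $M$ by composition with
$\psi_{j,t}$. So~(\ref{sweep}) reads
\[ \mathcal F(\tau;t)=\psi_{n,t_n}\circ\cdots\circ\psi_{1,t_1}(p)\in M \]
for small $t$. The partial derivatives of this map at $t=0$ are
$u_1,\ldots,u_n$. Its image is therefore a neighborhood of $p$ in $M$, and this
neighborhood lies in $S_\tau$. \EPf

\medskip

The polynomial just found might a priori change from one component of the
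regular set to another, and there might be infinitely many components.
Theorem~\ref{glue} in the appendix rules out such a change. Together with
Proposition~\ref{degree}, it shows that $M$ is real analytic and lies in the
zero set of a polynomial $P$ of degree at most $D(n)$, with $dP\neq0$ on a dense
subset of $M$.

Suppose next that $M\subset\R^N$ has codimension at least two. Let $T$ be a tube
over $U\subset M$ as in Lemma~\ref{tube}, with outer unit normal $\xi$. We have
just seen that $T$ is analytic. The map $\pi(y)=y-\epsilon\xi(y)$ is then
analytic and of constant rank $n$, and its image is $U$. Hence $U$ is analytic,
and so is $M$.

Near a point of $T$ where $dP\neq0$, the tube coincides with the zero set of its
polynomial $P$, and $\xi=\pm\nabla P/|\nabla P|$. So $\pi$ maps a small
semialgebraic open subset of $T$ onto a semialgebraic open subset of $M$. The
Zariski closure of the latter has dimension $n$, and it contains $M$ by analytic
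continuation. This proves part~1 of Theorem~\ref{main}.

\section{Tautness}

Let $M$ be a properly embedded Dupin submanifold of $\R^N$. Fix $v\in\nu_pM$ and
put $x=e(v)$. We place the origin at $p$ and write $M$ near $p$ as a graph
$f(y)=y+u(y)$, with $y\in T_pM$ and $u(y)\in\nu_pM$. By part~1, $u$ is analytic.
Consider
\[ h_s=\tfrac12(1-s)|f|^2-\langle x,f\rangle. \]
Then $h_0$ differs from $L_x\circ f$ by a constant, and
$\partial_s\,d^2h_s(0)=-I$. So Lemma~\ref{degenerate} applies.

Suppose that alternative~(b) holds at $(y,s)$, with $s<1$, and let
$b=\nabla h_s(y)\in T_pM$. The function
\[ h_s-\langle b,\cdot\rangle=\tfrac12(1-s)|f|^2-\langle x+b,f\rangle \]
has a critical point at $y$, and it has the same second and third derivatives as
$h_s$. Up to an additive constant it equals $(1-s)L_{x'}\circ f$, where
$x'=(x+b)/(1-s)$. Hence $x'-f(y)$ is a fold, contrary to Lemma~\ref{folds}(a).

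Therefore alternative~(a) holds. In other words, $e^{-1}(x)$ is, near $v$, a
submanifold of dimension $\dim\ker de_v$. By Theorem~\ref{wies}, $M$ is taut.
This proves part~2.

As for the converse statements, a fold is an isolated point of its fiber
although $de$ is singular there. So a taut submanifold has no folds, by
Theorem~\ref{wies}, and we recover the result of Miyaoka and Pinkall. Also, by
Lemma~\ref{folds}, the focal set of a submanifold that is not Dupin contains a
hypersurface.

\medskip

When analyticity is given, the ambient space need not be Euclidean. A point is a
\emph{fold point} of a map between manifolds of equal dimension if the
differential has a one-dimensional kernel there, and the Jacobian determinant
has nonzero derivative along this kernel. For the map $e$, these are the folds
considered above.

\begin{thm}\label{riem}
A properly embedded real analytic submanifold $M$ of a complete real analytic
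Riemannian manifold $Y$ is taut if and only if its normal exponential map has no
fold points.
\end{thm}

\Pf Necessity follows from Theorem~\ref{wies}, as before. For sufficiency, fix
$v\in\nu M$ and identify $TY$ with $T^*Y$. The time-one geodesic flow restricts
to an analytic Lagrangian immersion $\theta:\nu M\to T^*Y$ that lifts
$\exp^\perp$. Take analytic coordinates $x$ centered at $\exp^\perp v$, with
dual coordinates $\eta$. Choose a symmetric matrix $B$ such that the Lagrangian
subspace $\{d\eta=B\,dx\}$ is transversal to the image of $d\theta_v$. Then
$y=\eta-Bx-\eta(\theta(v))$ is a coordinate system on $\nu M$ centered at $v$.
Since $\sum dx_i\wedge dy_i$ vanishes on $\nu M$, the map $\exp^\perp$ takes the
form $x=\nabla h(y)$ for an analytic function $h$.

Let $y(t)$ be the coordinates of $tv$, and put $h_s=h(\,\cdot+y(1+s))$. A
nonzero vector $Z\in\ker d^2h(0)$ corresponds to a nonzero $M$-Jacobi field $J$
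along $t\mapsto\exp^\perp(tv)$ with $J(1)=0$, and $Z$ is the covector dual to
$J'(1)$. Let $Z(t)$ be the image of $Z$ under the differential of multiplication
by $t$ in $\nu M$. In our coordinates,
\[ J(t)=d^2h(y(t))\,Z(t). \]
Differentiating at $t=1$ and pairing with $Z$, we get
\[ \partial_s|_{s=0}\,d^2h_s(0)(Z,Z)=|J'(1)|^2>0; \]
this is the well-known regularity of exponential maps, cf.~\cite{Wa}. So
Lemma~\ref{degenerate} applies. Alternative~(b) would give a fold point of
$\nabla h$. Hence (a) holds, and Theorem~\ref{wies} shows that $M$ is taut. \EPf

\section{Finiteness}

We now prove part~3 of Theorem~\ref{main}. A semialgebraic set has
\emph{complexity at most $C$} if it can be described by at most $C$ polynomials
of degree at most $C$. By quantifier elimination and cylindrical decomposition,
the complexity of a projection, of the closure, or of a union of connected
components of such a set is bounded in terms of $C$ and the ambient dimension.

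\begin{lem}\label{complexity}
A compact Dupin submanifold $M$ of $\R^N$ is a Nash submanifold whose complexity
is bounded in terms of $N$.
\end{lem}

\Pf We know that $M$ is analytic. Suppose first that it is a hypersurface, and
let $P$ be its polynomial. The set $M\cap\{dP\neq0\}$ is dense in $M$. It is
also open and closed in the smooth hypersurface $\{P=0,\ dP\neq0\}$. So $M$ is
the closure of a union of components of that hypersurface, and the bound on
$\deg P$ gives the claim.

In higher codimension, apply this to a thin tube $T$ of radius $\epsilon$ over
all of $M$. The set of points at distance $\epsilon$ from $T$ has bounded
complexity. It is the disjoint union of $M$ and the tube of radius $2\epsilon$,
so $M$ is one of its components. \EPf

\medskip

Let $M^n$ be a compact Dupin submanifold of $\R^N$. The critical set of $e$ is
semialgebraic, by the lemma. It meets each ray of $\nu M$ in a finite set, so
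its dimension is at most $N-1$. By the previous section, each of its points lies
on a submanifold of positive dimension that consists of critical points and on
which $e$ is constant. Hence the focal set is semialgebraic of dimension at most
$N-2$.

Finally, we may replace $\R^N$ by the affine hull of $M$. Since $M$ is taut, it
is tight, and Kuiper's theorem~\cite{Ku} (see also~\cite{CR1}) gives
$N\leq\frac12n(n+3)$. Coste and Shiota~\cite{CS} proved that, for given $N$ and
$C$, the Nash submanifolds of $\R^N$ of complexity at most $C$ fall into
finitely many Nash diffeomorphism classes. In view of Lemma~\ref{complexity},
this finishes the proof of Theorem~\ref{main}.

\begin{cor}
For each $n$, only finitely many compact connected $n$-manifolds, up to
diffeomorphism, admit a taut embedding into some Euclidean space.
\end{cor}

\section{Construction of taut submanifolds}\label{constr}

Theorem~\ref{main} reduces tautness to a condition that can be tested on a dense
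subset. We apply this to the unions of parallel symmetric submanifolds studied
in~\cite{GO}, allowing a profile of any dimension.

For $i=1,\ldots,r$, let a compact connected group $K_i$ act on $V_i$ by an
irreducible s-representation, and let $K_iv_i$ be a nontrivial extrinsically
symmetric orbit. Such an orbit has parallel second fundamental form~\cite{Fe}.
The group $K=K_1\times\cdots\times K_r$ acts on
$V=V_0\oplus V_1\oplus\cdots\oplus V_r$, trivially on $V_0$. Set
\[ F=V_0\oplus\R v_1\oplus\cdots\oplus\R v_r,\qquad
W=\bigoplus_{i=1}^rT_{v_i}(K_iv_i), \]
and let $F'$ be the complement in $F$ of the hyperplanes $F\cap v_i^\perp$.

\begin{prop}\label{rot}
Let $L$ be a properly embedded submanifold of $F$ such that $L\cap F'$ is dense
in $L$. Assume that $M=KL$ is a properly embedded submanifold of $V$ of
dimension $\dim L+\dim W$. Then $M$ is taut if and only if $L$ is taut.
\end{prop}

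\Pf It suffices to show that $M$ has a fold if and only if $L$ has one. By
Lemma~\ref{folds}(b) and $K$-invariance, we need only consider foot points
$p\in L\cap F'$. At such a point $T_p(Kp)=W$ and $T_pM=T_pL\oplus W$. The space
$W$ does not depend on $p$, so $\alpha(T_pL,W)=0$. Thus, if $p$ is a critical
point of $L_x$ on $M$, the Hessian is the direct sum of the Hessians of the
restrictions of $L_x$ to $L$ and to $Kp$.

If $x-p$ is a fold of $M$, the kernel of the Hessian lies in one of the two
summands, and we obtain a fold of $L$ or of $Kp$. The orbit has none, because
its second fundamental form is parallel. So $L$ has a fold.

Conversely, let $x-p$ be a fold of $L$ in $F$. By Lemma~\ref{folds}(b), the
endpoints of the nearby folds fill a hypersurface of $F$. If an open piece of it
lay in $v_i^\perp$, then the corresponding folds, which are tangent to it, would
lie in $v_i^\perp$. So would their foot points, which is impossible for foot
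points in $F'$. We may therefore assume that $x\in F'$. The $V_i$-components
then satisfy $x_i=t_ip_i$ with $t_i\neq0$, and the Hessian of $L_x$ along the
orbit $K_ip_i$ is $t_iI$. Hence the Hessian is nondegenerate on $W$, and $x-p$
is a fold of $M$. \EPf

\medskip

By~\cite[Theorem~1.1]{GO}, every full irreducible inhomogeneous properly
embedded almost symmetric submanifold is of this form, with $L$ a curve. Here we
count the groups $SO(k)$ and $SO(k')$ of that theorem among the $K_i$; the curve
meets each of their hyperplanes in at most two points. A curve is Dupin
precisely when its curvature vector is parallel. We deduce:

\begin{cor}
A full irreducible inhomogeneous properly embedded almost symmetric submanifold
is taut if and only if its profile curve $L$ is a circle or a straight line.
\end{cor}

\section{Appendix: Hypersurfaces that are algebraic on a dense set}

The following result does not involve the Dupin condition. The middle step of
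the proof is a variant of the Wronskian test for linear dependence. The last
step is a special case of a theorem of Malgrange~\cite[Chapter~VI]{Ma}.

\begin{thm}\label{glue}
Let $M$ be a connected $C^\infty$ hypersurface of $\R^{n+1}$ and let $D$ be an
integer. Suppose that each point of a dense subset of $M$ has a neighborhood in
$M$ on which some nonzero polynomial of degree at most $D$ vanishes. Then there
is an irreducible polynomial $P$ of degree at most $D$ that vanishes on all of
$M$. Moreover, $dP\neq0$ on a dense subset of $M$, and $M$ is real analytic.
\end{thm}

\Pf For $p\in M$, let $I_p$ be the ideal of real polynomials whose restriction
to $M$ is flat at $p$, that is, vanishes there to infinite order. Write $M$ near
$p$ as a graph over $\R^n$. Then $I_p$ is the kernel of the Taylor homomorphism
\[ \R[x_1,\ldots,x_{n+1}]\to\R[[y_1,\ldots,y_n]], \]
whose image contains $\R[y_1,\ldots,y_n]$. So $I_p$ is prime of height at most
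one. It is therefore zero or generated by an irreducible polynomial.

Denote by $\mathcal P_d$ the space of polynomials of degree at most $d$. The
condition $I_p\cap\mathcal P_D\neq0$ is closed in $p$, because the unit sphere
of $\mathcal P_D$ is compact. By hypothesis it then holds everywhere. So each
$I_p$ is generated by an irreducible polynomial $P_p$ of degree at most $D$.
Choose one, say $P$, whose degree $d$ is as large as possible. The set
\[ \Omega=\{p\in M: P\in I_p\} \]
is closed and nonempty. We claim that it is open.

Let $p\in\Omega$. As $P$ is irreducible, $I_p\cap\mathcal P_d=\R P$. Take a
local parametrization $\varphi$ of $M$ around $p$, and use it to identify points
of $M$ with their parameters. Let $N_q^k\subset\mathcal P_d$ consist of the
polynomials $Q$ such that the $k$-jet of $Q\circ\varphi$ at $q$ is zero. The
spaces $N^k_p$ decrease with $k$, so $N_p^k=\R P$ for some $k$. For $q$ near
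$p$, semicontinuity gives $\dim N_q^k\leq1$. On the other hand,
$N_q^k\supset I_q\cap\mathcal P_d$, and the latter space is nonzero by the
choice of $d$. Hence
\[ N_q^k=I_q\cap\mathcal P_d \]
is a line that depends smoothly on $q$. Let $Q_q$ be a smooth generator. Then
\[ \partial_y^\beta(Q_q\circ\varphi)(y)\big|_{y=q}=0 \]
for every multi-index $\beta$. Differentiate this identity with respect to
$q_i$. The term in which the derivative falls on the point $y=q$ vanishes, being
an identity of the same family. What remains says that
$\partial Q_q/\partial q_i\in I_q\cap\mathcal P_d=\R Q_q$. So the line $\R Q_q$
is constant near $p$, and it equals $\R P$. This proves the claim.

By connectedness, $I_p$ is generated by $P$ for all $p\in M$. In particular $P$
vanishes on $M$. A nonzero partial derivative of $P$ has smaller degree, so it
is flat at no point of $M$. Hence $dP\neq0$ on a dense subset.

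It remains to prove analyticity. Write $M$ near a given point as a graph
$z=u(y)$, with $y$ near $0\in\R^n$. Then $P(y,u(y))=0$, so $\partial_zP$ is not
the zero polynomial. The Taylor series of $u$ at $0$ is an algebraic power
series, and therefore converges~\cite[Section~8.1]{BCR}. Its sum $\hat u$
satisfies $P(y,\hat u(y))=0$, whence
\[ P(y,z)=(z-\hat u(y))\,R(y,z) \]
with $R$ analytic. The functions $R(y,u(y))$ and $\partial_zP(y,u(y))$ have the
same Taylor series at $0$, namely that of $R(y,\hat u(y))$, and this series is
nonzero by the previous paragraph. So $R(y,u(y))$ is not flat at any point near
$0$, and it is nonzero on a dense subset of a neighborhood of $0$. From
$(u-\hat u)\,R(y,u)=0$ we conclude that $u=\hat u$ near $0$. \EPf

\end{document}
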